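# A Polynomial-Time Approximation Scheme for Economic Lot Scheduling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Segev (2026) gave the first constant-factor approximation for the economic lot scheduling problem, with ratio 18 against unrestricted dynamic policies. We improve the ratio to $1+\varepsilon$ for every fixed $\varepsilon>0$. The number of commodities, the setup times and the costs are arbitrary, and the machine load may be arbitrarily close to 1.

## 1. Introduction

There are $n$ commodities and one machine. Commodity $i$ has demand rate $d_i>0$, production rate $p_i>d_i$, setup cost $K_i>0$, setup time $s_i\ge0$ and holding cost $h_i>0$, all rational. A run is a setup followed by uninterrupted production. Runs may not overlap, initial stocks are chosen freely, and stocks must stay nonnegative. OPT is the infimum of the long-run average cost over all dynamic policies. Write
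$$\rho_i=d_i/p_i,\qquad c_i=h_ip_i,\qquad w_i=c_i\rho_i,\qquad W=\sum_i w_i,\qquad \kappa=1-\sum_i\rho_i .$$
As in the proofs of [10], we assume $\kappa>0$.

**Previous results.** The problem goes back to Rogers [9] and Bomberger [3], and its cyclic formulations are NP-hard [6, 7]. The best guarantee I know of is Segev's 18-approximation [10]. That paper mentions a possible route to a ratio of about 8.48 and asks for improvements. An approximation scheme is known for the related data broadcast problem with unit lengths and bounded costs [8].

**Theorem 1.** For every fixed $\varepsilon>0$, a deterministic polynomial-time algorithm computes a rational $L$ and a polynomial-size description of a feasible cyclic policy $\Pi$ such that
$$L\le \mathrm{OPT}\le \mathrm{cost}(\Pi)\le(1+\varepsilon)L .$$

The description consists of a directed acyclic graph that encodes release times, together with an explicit dispatching rule. Some compression is unavoidable, because good cycles can have exponentially many runs [10]. One period can be written out in time polynomial in $n$, $1/\kappa$ and the largest integer in the input.

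The exponent of the running time grows very quickly with $1/\varepsilon$. Also, the policy of [10] supports polynomial-time queries for the activity at a given time, and I do not prove this for the present policy.

We use two results of [10]:

- OPT equals the infimum over cyclic policies (Lemma 2.1 there).
- A number $\Gamma$ with $\mathrm{OPT}\le\Gamma\le18\,\mathrm{OPT}$ is computable in polynomial time (Theorem 1.1 there).

**Method.** We relax schedules to *plans*, in which jobs have release times and priorities and may overlap. At a given priority level, a very short job of lower priority does negligible harm, and a very long one does harm given by an explicit quadratic formula. Jobs of intermediate length are *pinned*: they are promoted to that level, so that their timing can be optimized. Only a bounded number of levels and pinned lengths matter at each time scale, so a dynamic program finds a nearly optimal plan.

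Sections 3–7 treat instances without a dominant commodity. Section 8 removes this restriction.

Time reversal, summation over priority prefixes and the triangle bound for blocking come from [10]. The quadratic formula is a fluid version of Cobham's [5]. Identity (1) below is a conservation law of the kind used for polling systems [4]. Time stretching follows [1], and the randomly shifted dyadic dynamic program follows [2].

## 2. Preliminaries

We reverse time. The stock of $i$ divided by $p_i$ becomes a workload $q_i\ge0$. Fluid arrives at rate $\rho_i$, is produced at rate 1 in order of arrival, and costs $c_i$ per unit per unit time. A *lot* of size $\ell$ occupies a *block*: production for time $\ell$, followed by the setup.

A bar denotes a time average. The symbol $\sum^*$ denotes a sum per unit time over lots or jobs. For random objects both include an expectation.

Let $A$ be a set of commodities, and put $V=\sum_Aq_i$, $r=\sum_A\rho_i$ and $g=1-r$. Call a time *off* if no commodity of $A$ is being produced. Then $V'=\mathbf 1_{\rm off}-g$. In a cyclic schedule $VV'$ has mean zero, so
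$$g\bar V=\overline{V\mathbf 1_{\rm off}}\ \ge\ \frac r2\sum\nolimits^*x^2, \tag{1}$$
where $x$ ranges over the lengths of any family of disjoint off intervals.

**Lemma 2.** Suppose $F\ge0$ never rises faster than rate $\gamma$, or never falls faster than rate $\gamma$. Then $F^{\gamma'}(t)=\sup_{z}\,(F(z)-\gamma'|t-z|)$ has mean at most $(1+2\gamma/\gamma')\bar F$.

*Proof.* A component of $\{F>y\}$ on which $F$ has supremum $y+y'$ has length at least $y'/\gamma$. Passing to $\{F^{\gamma'}>y\}$ extends it by at most $y'/\gamma'$ on each side. Integrate over $y$. ∎

**Constants.** We use powers of two
$$\varepsilon\gg\zeta\gg\eta\gg\xi\gg\vartheta\gg1/\Lambda\gg1/M,$$
each sufficiently small in terms of the earlier ones. The constant $\vartheta$ appears only in Section 8. The algorithm tries every $\Lambda\in\{\Lambda_0^{9^m}:0\le m<1/\xi\}$, for a large $\Lambda_0$.

Constants in $O(\cdot)$ are absolute. Constants in $O_\zeta(\cdot)$ may depend on $\zeta$ and earlier parameters, and likewise for other subscripts. The letter $C$ denotes constants that depend only on parameters preceding $\Lambda$.

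A cost is *negligible* if it is $O(\varepsilon\Gamma)$. Examples are $O_\varepsilon(\zeta\Gamma)$, $O_\zeta(\eta\Gamma)$, $O_\eta(\xi\Gamma)$, $C\Gamma/\Lambda$ and $C\Lambda^2\Gamma/M$. It suffices to prove the ratio $1+O(\varepsilon)$.

Until Section 8 the instance is *balanced*: every $i$ has $\rho_i\le1-\varepsilon$ or $w_i\le(1-\varepsilon)W$.

## 3. Scales

### Lot sizes

Put $\pi_0=W/\varepsilon^4$ and $g(z)=1-\sum_{c_i\ge z}\rho_i$. Define
$$\alpha(c)=\int_{\min(c,\pi_0)}^{\pi_0}\frac{dz}{g(z)},\qquad \alpha_i=\alpha(c_i)+\frac{c_i}{\rho_i}+\pi_0,\qquad \hat K_i=K_i+\frac{s_i\Gamma}{\kappa}+\alpha(0)s_i^2 .$$

**Lemma 3.** In a cyclic schedule of cost $O(\Gamma)$, let $f_i$ be the frequency of lots of $i$, and let $E_i=\sum^*\ell^2$ over these lots. Then $\sum_i(\hat K_if_i+\alpha_iE_i)=O_\varepsilon(\Gamma)$.

*Proof.* Let $H$ be the holding cost and $E_0=\sum_if_is_i^2$. Applying (1) to singletons gives
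$$WE_0+\sum_i(W-w_i)E_i\le2H.$$
Identity (1) also shows that the production times of $i$ contribute $\rho_i\bar q_i$ to $\bar q_i$. A lot contributes area at least $(1-\rho_i)\ell^2/2$, so $\sum_i(1-\rho_i)(c_i/\rho_i)E_i\le2H$.

We have $w_i\le c_i/\rho_i$, and $c_i/\rho_i\le4W$ when $\rho_i\ge1/2$. Balance therefore gives $\sum_i(W+c_i/\rho_i)E_i=O(H/\varepsilon)$.

Let $E(z)=E_0+\sum_{c_i<z}E_i$. Since $1/g=1+r/g$, (1) gives $E(z)/g(z)\le E(z)+2\sum_{c_i\ge z}\bar q_i$. Integrating over $(0,\pi_0)$ yields
$$\alpha(0)E_0+\sum_i\alpha(c_i)E_i\le\pi_0\Big(E_0+\sum_iE_i\Big)+2H .$$
Finally, $\sum_is_if_i\le\kappa$. ∎

Let $T_i$ be the power of two with $\hat K_i\le\alpha_i\rho_i^2T_i^2<4\hat K_i$, and put $a_i=\alpha_i\rho_i^2T_i$. Since $E_i\ge\rho_i^2/f_i$, the AM–GM inequality gives $a_i\le\hat K_if_i+\alpha_iE_i$. Hence
$$\sum_ia_i=O_\varepsilon(\Gamma),\qquad \hat K_i/T_i\le a_i,\qquad w_iT_i\le a_i,\qquad\sum_is_i/T_i=O_\varepsilon(\kappa). \tag{2}$$

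A *job* of commodity $i$ has a production amount $\ell\le\rho_iT_i/\xi^3$ and a length $x\in[\ell+s_i,\ell+2s_i]$. It is executed as production, then setup, then idling. Its *overhead* is $x-\ell$.

### Levels

Put $\varphi_i=w_i/(\rho_i+\xi^3s_i/T_i)\le c_i$. Every job satisfies $c_i\ell\le\varphi_ix$.

Let $\pi_k=\pi_0(1+\varepsilon)^{-k}$. The *level* $k(i)$ is the least $k\ge0$ with $\pi_k\le\varphi_i$. The largest level $N$ is polynomial in the input length. Put $\Delta_k=\pi_k-\pi_{k+1}$ for $k<N$, $\Delta_N=\pi_N$, and
$$A_k=\{i:k(i)\le k\},\qquad r_k=\sum_{A_k}\rho_i,\qquad g_k=1-r_k,\qquad k^+(i)=\max(k(i),1).$$
Note that $r_0\le\varepsilon^4$.

The *size* of a job is $\|J\|=\min(\alpha(0),\alpha_i)x^2+\alpha_i\ell^2$. Then
$$\max\Big\{\pi_0x^2,\ c_i\ell^2,\ \frac12\sum_{k<k^+(i)}\frac{\Delta_kx^2}{g_k}\Big\}\le\|J\|\le8\hat K_i+3\alpha_i\ell^2. \tag{3}$$
For the third term, use $g_k\ge\max(g(z),\rho_i)$ when $k<k(i)$ and $z\le\pi_k$. When $k(i)=0$, use $g_0\ge1/2$.

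### Groups

Put $U_i=\rho_i+s_i/(\xi^2T_i)$. Then $\pi_{k(i)}U_i\le Cw_i$ and $\sum_{k(i)>k}U_i\le Cg_k$.

Level 0 is a *key*. The key following a key $j$ is the least $k$ with $\sum_{j<k(i)\le k}U_i>\eta g_j$. A *group* consists of a key and the subsequent levels before the next key.

Within a group, $g$ varies by a factor less than 2. Across groups, $g$ halves within every $C$ consecutive keys. Indeed, until it falls below $g_j/2$, each step uses at least $\eta g_j/2$ of a total of at most $Cg_j$.

A group and its levels are *tight* if its key has $g_j\le(2/\xi)\sum_i(U_i-\rho_i)$. Tight levels have $\kappa\le g_k\le C\kappa$, so there are at most $C$ tight groups.

**Lemma 4.** We can compute numbers $b_k$ such that:

1. $\sum_kb_k\le C\Gamma$ and $b_k\ge\sum_{k(i)=k}a_i$.
2. $b_k\ge\Gamma$ if $k=0$ or $k$ is a tight key.
3. $b_{k+1}\ge b_k/(1+\varepsilon/2)$.
4. If $j$ is a key, then $b_k\le2b_j$ throughout its group, and $b_k/g_k\le Cb_j/g_j$ for all $k\le j$.

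*Proof.* Let group $m$ have key $j_m$. Let $e_m$ be the sum of its $a_i$, plus $\Gamma$ if the group is first or tight. Choose $\beta=1-1/C\ge1/(1+\varepsilon/2)$ so that $g_{j_m}/g_{j_{m'}}\le2\beta^{m-m'}$ for $m'\le m$. Put $G_m=\sum_{m'\le m}\beta^{m-m'}e_{m'}$. For $k$ in group $m$ set
$$b_k=G_m(1+\varepsilon/2)^{j_m-k}+\sum_{i\in A_k}a_i(1+\varepsilon/2)^{k(i)-k}.$$
The claims follow from $b_k\le2G_m$, $b_{j_m}\ge G_m\ge\beta^{m-m'}G_{m'}$ and geometric summation. ∎

### Frames

The *work scale* of level $k$ is $v_k=b_k/\pi_k$, and its *time scale* is $\sigma_k=v_k/g_k$. Both grow by a factor of at least $1+\varepsilon/3$ per level.

Let $L_i$ be the least power of two that is at least $\Lambda^2(a_i/w_i+\sigma_{k^+(i)-1})$. Let $L_*$ be the least power of two that is at least $\Lambda^2\sigma_0$, and put $h=L_*/M$. The multiples of $L_i$ cut time into *frames* of commodity $i$. Each frame has $M$ equal *slots*.

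Put $u_k=\sum_{A_k}U_iL_i$. For $k\ge1$ we have $\sum_{k(i)=k}w_i\le C\pi_kg_{k-1}$, so $\sum_{k(i)=k}w_iL_i\le C\Lambda^2(b_k+b_{k-1})$. For $k=0$ this sum is at most $C\Lambda^2b_0$. Therefore
$$\sum_iw_iL_i\le C\Lambda^2\Gamma,\qquad\sum_k\Delta_ku_k\le C\Lambda^2\Gamma,\qquad u_k\le C\Lambda^2v_k. \tag{4}$$

## 4. Plans

A *plan* gives every frame $[t_F,t_F+L_i]$ at most $L_i/(2\xi^2T_i)$ jobs, with release times $t_J$ in the frame and total production $\rho_iL_i$. Their total length is thus between $\rho_iL_i$ and $U_iL_i$.

In the *ideal execution*, every job starts at its release time, regardless of overlaps. We require the ideal production of each frame's jobs by time $t\ge t_F$ to be at most $\rho_i(t-t_F+L_i/M)$. Hence the ideal workload
$$q_i^0(t)=\rho_i(t+L_i/M)-(\text{cumulative ideal production})$$
is nonnegative. Delaying a job by time $z$ preserves nonnegativity and costs $c_i\ell z$. By (2) and (3), every plan satisfies
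$$\sum\nolimits^*\|J\|=O_\xi(\Gamma). \tag{5}$$

**Ranks.** A *standard length* is an integer power of $1+\eta$. A standard length $x$ is *eligible* for $i$ if there is a key $k<k^+(i)$, called a *witness*, with
$$v_k/\Lambda\le x\le\Lambda v_k,\qquad g_k\le\Lambda^4g_j\ \text{ for every }j\text{ with }\sigma_j\le L_i .$$
Let $p(x)$ be the first key with $x\le\Lambda v_{p(x)}$.

A job is either *ordinary*, with rank $k(i)$, or *pinned*, with eligible length and rank $p(x)$. For pinned jobs of rank 0, the intervals $[t_J,t_J+x_J)$ must be disjoint. We call these intervals *marks*. Let $R(t)$ be the time remaining in the mark whose interior contains $t$, and 0 if there is none.

**Value.** Let $\mathrm{In}_k[t_0,t]$ be the total length of jobs of rank at most $k$ released in $[t_0,t]$. For $j=1,\dots,6$ define
$$Z_k^j(t)=\sup_{t_0\le t}\big(\mathrm{In}_k[t_0,t]-(1-j\eta g_k)(t-t_0)\big).$$
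This is the backlog of a slightly slowed machine. The index $j$ counts units of spare speed, which we spend one at a time.

A job is *$k$-long* if $x>\Lambda^8v_k$. By (4), its rank then exceeds $k$. Let $p^+$ be the rank of a pinned job, and $k^+(i)$ for an ordinary job. With $W^+=\sum_{A_0}(c_i-\pi_0)\rho_i$, the *penalty* of a job is
$$\psi(J)=\sum_{k<p^+}\frac{\Delta_kx^2}{g_k}\chi_k+\mathbf 1[J\text{ is 0-long}]\frac{W^+x^2}{2},\qquad 
\chi_k=\begin{cases}(r_k+\zeta)/2&J\text{ is $k$-long},\\ 1/\eta&\text{otherwise.}\end{cases}$$
Thus $\psi(J)=O(\|J\|/\eta)$. The value of a plan is
$$\mathrm{val}_j=\sum\nolimits^*\big(K_i+\psi(J)\big)+\sum_ic_i\bar q_i^0+\sum_k\Delta_k\Big(\bar Z_k^j-\frac12\sum\nolimits^*_{\text{rank}\le k}x^2\Big)+\sum\nolimits^*_{k(i)=0}(c_i-\pi_0)\ell R(t_J).$$
Every term is nonnegative, because $Z_k^j$ is at least the total remaining ideal running time of the released jobs of rank at most $k$.

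**Alarms.** A *bulk frame* has $\xi^3L_i/T_i$ ordinary jobs, each of maximum production and overhead $s_i$, released at the start of the last slot. No frame has smaller total length.

An *alarm* is a pair $(I,k)$, where $k$ is tight and $I$ is an open interval with $|I|\ge\Lambda^3\sigma_k$. For each $i\in A_k$ with $L_i\le|I|$, it replaces every frame of $i$ that starts in $I$ by a bulk frame. Let $I^*$ be $I$ extended to the right by $2|I|$.

**Lemma 5.** Apply a family of alarms, and let $\phi$ be the density of $\bigcup I^*$.

(a) Suppose $k$ is not tight, or $(t_0,t)\subseteq I$ for an alarm $(I,k)$. Then the jobs of $A_k$ released in $[t_0,t]$ have total length at most $(r_k+\xi g_k)(t-t_0)+3u_k$.

(b) Each $Z_k^j$ increases by at most $2u_k$. The new $\mathrm{val}_{j-1}$ is at most the old $\mathrm{val}_j$ plus $C\Lambda^2\Gamma\phi$.

*Proof.* (a) Apart from three frames per commodity, we count whole frames. Their total overhead rate is at most $\xi g_k$: by the definition of tightness in the first case, and by (2) in the second.

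(b) Only replaced frames containing $t_0$ or $t$ can increase $\mathrm{In}_k[t_0,t]$, and they add at most $2u_k$.

Suppose $t\notin\bigcup I^*$. Among the alarms that replace a frame containing $t_0$, take $(I,k')$ with $k'$ largest. The increase is at most $u_{k'}$, and $t-t_0\ge|I|$. One unit of spare speed absorbs it, since $\eta\kappa\Lambda^3\sigma_{k'}\ge u_{k'}$.

The other terms increase by at most $Cw_iL_i$ per unit time in a replaced frame of $i$. All replaced frames lie in $\bigcup I^*$. Now use (4). ∎

## 5. From a plan to a schedule

**Lemma 6.** Let $\rho_i\le1/2$, and suppose $F\ge0$ never falls faster than rate 2. In any plan, the jobs of $i$ satisfy
$$\sum\nolimits^*c_i\ell F(t_J)\le\varepsilon c_i\bar q_i^0+O(w_i\bar F/\varepsilon).$$

*Proof.* Let $t(z)$ be the time at which the cumulative released production of $i$ reaches $\rho_i(z+L_i/M)$. The left side is $w_i$ times the mean of $F(t(z))$.

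Let $y$ be the amount released but not ideally produced at time $t$. It is ideally produced within time $y$, so $(1-\rho_i)y\le q_i^0(t)$. Thus $|q_i^0(t)-y|\le q_i^0(t)$. Computing the area between the two cumulative curves in both directions shows that $|t(z)-z|$ has mean at most $\bar q_i^0/\rho_i$.

Finally, $F(t(z))\le\varepsilon|t(z)-z|+F^\varepsilon(z)$. Apply Lemma 2. ∎

**Proposition 7.** A periodic plan with $Z_k^2\le\Lambda^6v_k$ for all $k$ yields a cyclic schedule of cost at most $(1+O(\varepsilon))\mathrm{val}_2+O(\varepsilon\Gamma)$.

*Proof.* **The rule.** Whenever the machine is free, start a waiting job of least rank. Break ties by release time, with a marked job last among simultaneous jobs.

When a $k$-long job $B$ of length $x$ starts at $t_B$, the interval $I=(t_B,t_B+2x/g_k)$ becomes a *$k$-barrier*. If $k$ is tight, also raise the alarm $(I,k)$. This changes only future frames.

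A pinned job released during a $k$-barrier, with planned rank at most $k$ and $k<k(i)$, is *demoted*. Its rank becomes $k+1$, for the largest such $k$.

**Closing the cycle.** Run the rule on the frames in $[0,P')$, for a large multiple $P'$ of the period. Begin with a dummy job of rank $N+1$ and length $x_0=\Lambda^7v_N$, started just before the first releases. If $\eta\kappa P'\ge x_0$, the work left at time $P'$ is at most $\Lambda^6v_N+2u_N\le x_0$. All real jobs therefore run in $[x_0,P'+x_0]$, and the schedule can be repeated with period $P'$.

The dummy job and the leftover work add to the totals below an amount independent of $P'$ and polynomial in the scales. We choose $P'$ to make this negligible.

**Alarms.** Suppose $B$ is $j$-long for a tight key $j$. The intervals $I^*$ of its alarms lie in an interval of length
$$\frac{6x}{\kappa}\le\frac{6x^2}{\kappa\Lambda^8v_j}\le \frac{C\|B\|}{\Lambda^8\Gamma},$$
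by (3) and $b_j\ge\Gamma$. So $\phi\le C/\Lambda^8$ by (5). By Lemma 5, the modified plan has $\mathrm{val}_1$ at most the original $\mathrm{val}_2$ plus a negligible amount. Below, $Z_k$ is $Z_k^1$ for the modified plan, with planned ranks.

**Demotions.** During a $k$-barrier $I$ of $B$, the original plan releases at most $|I|+\Lambda^6v_k$ work of rank at most $k$. At least $r_k|I|-2u_k$ of it belongs to $A_k$. So the barrier demotes total length at most $3x$.

Fix $k'$. The job $B$ creates at most $Cx/(\Lambda^8v_{k'})$ barriers with $k\ge k'$. Every job demoted across level $k'$ has length at most $\Lambda v_{k'}$. Hence the squared lengths of the jobs that $B$ demotes across $k'$ sum to at most $Cx^2/\Lambda^7$. By (3) and (5),
$$\sum_{k'}\frac{\Delta_{k'}}{\eta g_{k'}}\sum\nolimits^*_{\text{demoted across }k'}x^2\le C\Gamma/\Lambda^7. \tag{6}$$

**Backlogs.** Let $N_k(t)$ be the unfinished length of released jobs of actual rank at most $k$. Let $t_B\le t$ be the last time at which the machine was idle or started a job $B$ of rank above $k$. Let $x$ be the length of $B$, or 0 in the idle case, and put $z=t-t_B$. Then
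$$N_k(t)\le\mathrm{In}_k[t_B,t]-(z-x)^+\le Z_k(t)+(x-\eta g_kz)^+ .$$
The last term has integral $x^2/(2\eta g_k)$.

If $B$ is $k$-long, only jobs of $A_k$ receive rank at most $k$ during its barrier. There Lemma 5(a) gives
$$N_k(t)\le x+3u_k-(1-\xi)g_kz-(x-z)^+ .$$
This bound becomes negative before the barrier ends, so the whole period attributed to $B$ lies within the barrier. The integral of $N_k$ over that period is at most
$$\frac{(x+3u_k)^2}{2(1-\xi)g_k}-\frac{x^2}2\le\frac{(r_k+\zeta)x^2}{2g_k}.$$

A job that waits for time $\omega_J$ contributes $x\omega_J+x^2/2$ to $\int N_k$. Its actual rank is at most $k(i)$. Multiply by $\Delta_k$, sum over $k$, and use (6). This shows that, up to a negligible amount, $\sum^*\pi_{k(i)}x\omega_J$ is at most the backlog terms of the value plus the $\chi_k$ terms of the penalties.

The true waiting cost is $c_i\ell\omega_J$. If $k(i)\ge1$, then $c_i\ell\le(1+\varepsilon)\pi_{k(i)}x$. If $k(i)=0$, then $c_i\ell\le\pi_0x+(c_i-\pi_0)\ell$. It remains to bound $\sum^*_{k(i)=0}(c_i-\pi_0)\ell\omega_J$.

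**Level 0.** Consider a level-0 job released at $t$, with $B,x,z$ as above for $k=0$. Let $R^+$ be the right-continuous version of $R$. The job does not wait for a marked job released at $t$. Hence
$$\omega_J\le R(t)+\big(Z_0(t)-R^+(t)\big)+(x-\eta g_0z)^+. \tag{7}$$
Let $F$ be $Z_0-R^+$ plus the maximum of the last term over all earlier such $B$ that are not 0-long. It is nonnegative and falls at rate at most 2.

Up to a negligible amount, $\Delta_0\bar F$ is at most the value. Here the penalties of ordinary rank-0 jobs cover their own terms $x^2/2$. Since $\Delta_0\ge W/(2\varepsilon^3)$, Lemma 6 bounds the cost due to $F$ by $O(\varepsilon)(\mathrm{val}_2+\Gamma)$. The cost due to $R$ is a term of the value.

If $B$ is 0-long, Lemma 5(a) gives instead $\omega_J\le((1+\varepsilon)x-(1-\varepsilon)z)^+$. There are two cases.

- Suppose $L_i\le\varepsilon\Lambda^8v_0$. The map $t(\cdot)$ in Lemma 6 moves points by at most $2L_i\le2\varepsilon x$. So $B$ costs commodity $i$ at most $(1+O(\varepsilon))(c_i-\pi_0)\rho_ix^2/2$. The $W^+$ term of $\psi(B)$ pays for this.
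- The other commodities have $\sum w_i\le C\pi_0/\Lambda^6$, by (4) and $b_0\ge\Gamma$. By Lemma 6 and (5), they cost $O(\varepsilon)(\mathrm{val}_2+\Gamma)$. ∎

## 6. From a schedule to a plan

A job's *type* records $x$, $\ell$ and whether it is pinned. Let $\mathcal G_i$ be the set of multiples of $\rho_iT_i/M$. We allow the following types, whose number is bounded by a constant for each commodity:

- $x\ge s_i+\xi\rho_iT_i/2$ is standard, and $\ell=x-s_i$ or $\ell\in\mathcal G_i$;
- the job is ordinary, $\ell\in\mathcal G_i$ and $x=\ell+s_i$.

The rest of a frame's production is carried by *closing jobs*. They are ordinary, have overhead $s_i$ and are released at the start of the last slot. All but at most one have maximum production.

A plan is *discrete* if:

- it has only allowed types and closing jobs;
- ordinary jobs are released at slot starts and pinned jobs at multiples of $h$;
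- no mark has a multiple of $L_*$ in its interior;
- the bound on each frame's ideal production still holds when all jobs are moved to the starts of their slots.

**Proposition 8.** For some $\Lambda$ in our list there is a random discrete plan with $\mathrm{val}_3\le(1+O(\varepsilon))\mathrm{OPT}$ and $Z_k^3\le\Lambda^5v_k$. Its law is invariant under a shift by $\max_iL_i$, and its closing jobs carry at most $C\rho_iL_i/M$ production per frame.

The rest of this section is the proof.

### 6.1 The jobs

Take a cyclic schedule of cost at most $(1+\varepsilon)\mathrm{OPT}$. Stretch time by $1+\zeta$ and shift it uniformly over its period. Call the result the *reference*. Its setups have length $(1+\zeta)s_i$. Write $q_i$ for its workloads and $V_k=\sum_{A_k}q_i$. Then $\sum_k\Delta_k\bar V_k=O(\Gamma)$.

Define
$$\eta_{-1}=20\eta,\qquad\eta_k=\eta_{k-1}\Big(1+\zeta^{-3}\sum_{k(i)=k}\frac{s_i}{\kappa T_i}\Big),\qquad\eta(i)=\eta_{k(i)-1}.$$
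By (2), every $\eta_k$ is $O_\zeta(\eta)$.

Fluid is *late* if the reference produces it after the end of the frame in which it arrives. Let $\lambda_i(t)$ be the unproduced fluid from frames that have ended by time $t$. Then $0\le q_i-\lambda_i\le\rho_iL_i$.

A lot is *regular* if $\ell\le\rho_iT_i/\xi^3$ and its block and all its arrival times lie in one frame. Each commodity has two buffers. Regular lots are handled as follows.

1. **$\ell<\xi\rho_iT_i$.** Put the fluid in buffer 1. If the buffer reaches $\zeta\rho_iT_i$, release its content as a job at the start of this lot.
2. **Otherwise, if $\eta(i)\ell\le\zeta s_i/10$.** Release a *main job* at the start of the lot. It has production $\ell$, and its length is $\ell+s_i$ rounded up to a standard length. Rounding adds at most $\zeta s_i/10$.
3. **Otherwise.** Release a main job at the start of the lot, with $x$ equal to $s_i+(1-\eta(i))\ell$ rounded down to a standard length, and production $x-s_i$. This leaves at most $2\eta(i)\ell$ fluid, which is handled at the ideal end of the main job.
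   - If $\eta(i)\ell\ge\zeta^2\rho_iT_i$, release it as a job.
   - If not, add it to buffer 2, and release that buffer after every $4/\zeta$ additions. In this case $s_i\le10\zeta\rho_iT_i$.

Both buffers hold $O(\zeta\rho_iT_i)$. A main job has length at most $1-\eta(i)$ times that of its block.

The remaining fluid is released in *batches*. For each irregular lot and each frame, the lot's non-late fluid from that frame is a batch. At each frame end, the late fluid and the buffer contents form a batch.

Put $B_i=T_i/\xi^2$. Cut a batch into equal jobs of production in $[\rho_iB_i,2\rho_iB_i)$, or keep it whole if it is smaller than $\rho_iB_i$. Jobs of a frame-end batch are released at the frame end. Other batch jobs are released when the reference starts producing their fluid.

At most three batches per frame are not entire lots with $\ell>\rho_iT_i/\xi^3$. They come from the lot whose arrivals straddle the frame's start, the block that straddles its end, and the frame-end batch.

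All jobs other than main jobs are called *extra*. They are ordinary and have overhead $s_i$.

A frame has $O(L_i/(\xi T_i))$ jobs. Before its end, their cumulative ideal production is at most the reference's production of the frame's fluid. So we have a plan, even without the allowance $\rho_iL_i/M$.

### 6.2 Extra jobs and holding costs

We bound the extra jobs using (2), (3) and Lemma 3.

- Buffer-1 jobs have frequency at most $\xi f_i/\zeta$, and each has $K_i+\|J\|=O(\hat K_i)$.
- In case 3, both $s_i$ and the leftover fluid are $O_\zeta(\eta\ell)$. By Cauchy–Schwarz, the resulting extra jobs have total size $O_\zeta(\eta^2\Gamma)$ per unit time. Their frequency is at most $\zeta f_i+O_\zeta(\eta/T_i)$.
- A batch job has $K_i+\|J\|=O(\alpha_i\rho_i^2B_i^2)$. The jobs of a batch from a lot with $\ell>\rho_iT_i/\xi^3$, if the batch exceeds that amount too, contribute $O(\xi\alpha_i\ell)$ per unit of fluid. This is $O(\xi\alpha_i\ell^2)$ per lot.
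- The expected late fluid of a frame is at most $\bar q_i$. So the other batch jobs number at most $C(1+\bar q_i/(\rho_iT_i))$ per frame in expectation. Since $L_i\ge\Lambda^2a_i/w_i$, they contribute at most $C(a_i+c_i\bar q_i)/\Lambda^2$ per unit time.

Thus $\sum^*_{\rm extra}\|J\|=O_\zeta(\eta^2\Gamma)$. The setup costs and penalties of extra jobs are negligible.

Releasing late fluid at frame ends saves $c_i\bar\lambda_i$ in holding cost. The additional holding costs are:

- $O(\zeta a_i)$ for the buffers;
- $c_i\ell^2/2$ for each extra job;
- $2\eta(i)c_i\ell s_i\le2\eta(i)c_i\ell^2$ for each lot in case 3;
- $w_iL_i/M$ for the allowance.

Hence
$$\sum_ic_i\bar q_i^0\le\sum_ic_i(\bar q_i-\bar\lambda_i)+O(\varepsilon\Gamma). \tag{8}$$

### 6.3 Pinning

Pin every main job of eligible length, except when:

- **(E1)** $V_k(t_J)>\Lambda^4v_k$ for some key $k$ with $p(x)\le k<k(i)$; or
- **(E2)** $p(x)=0$ and $[t_J,t_J+x]$ contains a multiple of $L_*$.

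Marks lie in distinct reference blocks, and only frame-end jobs can be released inside a mark. Since $R\le\Lambda v_0\le L_i/\Lambda$, the $R$ term is at most $C\Gamma/\Lambda$.

We next show that the penalty terms of main jobs with $\chi_k=1/\eta$ are negligible. Fix a group with key $j<k^+(i)$. Its terms for one job total $O_\varepsilon(\Delta_jx^2/(\eta g_j))$. They vanish for a pinned job with $x\le\Lambda v_j$.

**(i) $x>\Lambda^9v_j$.** A level $k$ of the group for which the job is not long has $v_k>\Lambda v_j$. By Lemma 4, $\pi_k\le2\pi_j/\Lambda$. These terms total $C\Gamma/\Lambda$ by (3) and (5).

**(ii) $\Lambda v_j<x\le\Lambda^9v_j$.** The length of a lot's main job does not depend on $\Lambda$, and these ranges are disjoint for the $1/\xi$ values of $\Lambda$. For some value, the total over all groups is $O_\varepsilon(\xi\Gamma/\eta)$ by Lemma 3. Fix this value.

**(iii) $x<v_j/\Lambda$.** These jobs have $\sum^*x\le Cg_j$, so they cost at most $Cb_j/\Lambda$.

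In the remaining cases $v_j/\Lambda\le x\le\Lambda v_j$ and the job is ordinary.

**(iv) The length is not eligible.** Let $j'$ be the first level with $g_{j'}<g_j/\Lambda^4$. Then $L_i\ge\sigma_{j'}$. Such commodities satisfy
$$\sum U_i\le u_{j'}/\sigma_{j'}+Cg_{j'}\le Cg_j/\Lambda^2,$$
so they cost at most $Cb_j/\Lambda$.

**(v) Exception (E2).** For each lot this has probability at most $1/\Lambda$. The total is at most $C\Gamma/\Lambda$.

**(vi) Exception (E1), with key $k$.** If $j\ge k$, then $V_j\ge\Lambda^3x$ throughout the block. By (1), $\sum^*x^2\le g_j\bar V_j/\Lambda^3$, and the cost is at most $C\Delta_j\bar V_j/\Lambda^3$.

For the keys $j<k$, (1) gives $\sum^*x\le g_k\bar V_k/(\Lambda^4v_k)$. By Lemma 4, their combined cost per unit length is at most
$$C\sum_{p(x)\le j<k}\frac{b_j}{g_j}\cdot\frac{x}{v_j}\le \frac{C\Lambda b_k}{g_k}.$$
The product is at most $C\Delta_k\bar V_k/\Lambda^3$.

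Each case has a negligible sum over all keys.

### 6.4 Backlogs and long jobs

**Setups of batch jobs.** Let $e_i(t)$ be the backlog of a queue that receives $s_i$ at each release of a batch job of $i$ and drains at rate $\zeta\eta s_i/T_i$. These rates sum to at most $\eta\kappa$, and $e_i\le2U_iL_i$. We claim that $\sum_i\pi_{k(i)}\bar e_i$ is negligible. Recall that $\pi_{k(i)}s_i\le w_iT_i/\xi^3$.

Give half of the drain rate to the at most three jobs per frame with production below $\rho_iB_i$. Their mean backlog is
$$O\big(s_iT_i/(\zeta\eta L_i)\big), \tag{9}$$
which costs at most $Ca_i/\Lambda^2$.

For the other jobs, put $o_i=(q_i-\lambda_i)/\rho_i$. This function rises at rate at most 1. The number of these jobs released in $[t_0,t]$ is at most
$$\frac2{B_i}\big(t-t_0+o_i(t_0^-)-o_i(t)\big),$$
plus 4 if the reference is producing non-late batch fluid of $i$ at time $t$. The extra 4 costs $O(\sum^*_{\rm extra}\|J\|)$.

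For the rest, apply Lemma 2 to $o_i$ with $\gamma'=\zeta\eta/(4\xi^2)-1$. The backlog is at most $(2s_i/B_i)(o_i^{\gamma'}-o_i)$. Its mean is at most $4s_i\bar o_i/(B_i\gamma')$, which costs $O(\xi/(\zeta\eta))\,c_i\bar q_i$. This proves the claim.

**The main inequality.** Fix $k$ and omit it from $V,g,r,u$. Put $\lambda=\sum_{A_k}\lambda_i$ and
$$\nu_i=\min\Big\{\frac{10\eta(i)}\zeta,\ \frac{\eta(i)s_i}{\zeta^2\rho_iT_i}\Big\}.$$
The recursion for $\eta_k$ gives $\sum_{A_k}\nu_i\rho_i\le\zeta\eta_kg$.

Credit each regular lot with $(1+\nu_i)\ell+(1+\zeta/2)s_i$. If its leftover fluid is released separately, then $s_i\le\nu_i\ell$. If the leftover goes to buffer 2, the lot pays $\zeta s_i/4$ toward that buffer's setup. So the credits of consecutive regular lots cover the lengths of the jobs they generate, and the buffer fluid released at frame ends, up to $O(\zeta\rho_iT_i)$.

In the supremum defining $Z_k^6(t)$, we may exclude $t_0\in(t_J,t_J+x_J]$ for main jobs $J$ of $A_k$, since $t_0=t_J$ is at least as good. Then every job generated by a regular lot of $A_k$ and released in $[t_0,t]$ comes from a lot that starts in $[t_0,t]$.

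Define three quantities.

- $\theta$ is the reference's off time for $A_k$ in $[t_0,t]$. We have $\theta\ge g(t-t_0)-V(t_0)$.
- $X(t_0,t)$ is the ideal running time of $k$-long main jobs within $[t_0,t]$.
- $\mathrm{res}(t)$ is the remaining time of the current reference block, if its lot is regular and generates a job of rank at most $k$. If the reference is producing a non-late batch job of $A_k$, it is that job's remaining production. Otherwise it is 0.

Now charge the released work to the reference's time in $[t_0,t]$. Production of $A_k$ is charged at rate 1. The setup credits, and pinned jobs of other commodities, are charged at rate at most $1-\eta_k$. The time counted by $X$ is not charged.

Charges after time $t$ total at most $\mathrm{res}(t)$. The late fluid released equals the late fluid produced plus $\lambda(t)-\lambda(t_0^-)$. The regular lots of $i$ that we charge contain at most $\rho_i(t-t_0)+q_i(t_0)$ fluid, apart from production after $t$. Hence
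$$\begin{aligned}\mathrm{In}_k[t_0,t]\le{}&(t-t_0-\theta)+(1-\eta_k)(\theta-X)+\lambda(t)-\lambda(t_0^-)+(1+\zeta)\mathrm{res}(t)\\&+(\zeta\eta_k+\eta)g(t-t_0)+O_\zeta(\eta)V(t_0)+\sum_{A_k}\big(e_i(t)+O(\zeta\rho_iT_i)\big).\end{aligned}$$
Since $\eta_k\ge20\eta$, we obtain
$$\mathrm{In}_k[t_0,t]-(1-6\eta g)(t-t_0)\le\lambda(t)-\lambda(t_0^-)-(1-\eta_k)X(t_0,t)+(1+\zeta)\mathrm{res}(t)+\mathrm{err}, \tag{10}$$
where
$$\mathrm{err}=O_\zeta(\eta)V(t_0)-\eta g(t-t_0)+\sum_{A_k}\big(e_i(t)+O(\zeta\rho_iT_i)\big).$$

The function $V$ falls at rate at most $g$. By Lemma 2, the supremum over $t_0$ of the first two terms of err has mean $O_\zeta(\eta)\bar V$. So err is negligible after summing with weights $\Delta_k$. By Lemma 3 and Section 6.2, the same holds for the excess of $(1+\zeta)\overline{\mathrm{res}}$ over $\frac12\sum^*_{\text{rank}\le k}x^2$.

**Paying for long jobs.** Put
$$Q(t)=\sup_{t_1\le t}\big((1-\eta_k)X(t_1,t)-g(t-t_1)\big).$$
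For $t_1<t_0$ we have $\lambda(t_0^-)\ge V(t_0)-u\ge X(t_1,t_0)-g(t_0-t_1)-u$. For $t_1\ge t_0$ we have $X(t_0,t)\ge X(t_1,t)$. Therefore
$$\lambda(t_0^-)+(1-\eta_k)X(t_0,t)\ge(Q(t)-u)^+ . \tag{11}$$

Let $Q^*$ be the backlog of a queue of speed $g$ that receives $(1-\eta_k)x$ at the release of each $k$-long main job. It exceeds $Q$ by at most the remaining ideal running time of such a job. The function $\frac12((Q^*-u)^+)^2$ falls at rate $g(Q^*-u)^+$. At each release it jumps by at least $\frac12((1-\eta_k)x-u)^2$. Consequently
$$\overline{(Q-u)^+}\ge\sum\nolimits^*\Big(\frac{((1-\eta_k)x-u)^2}{2g}-\frac{x^2}2\Big)\ge\sum\nolimits^*\frac{(r-\zeta)x^2}{2g},$$
with both sums over $k$-long main jobs. Replacing $r-\zeta$ by $r+\zeta$ has negligible total cost.

By (10) and (11), the backlog terms and the remaining $\chi_k$ terms together cost at most $\sum_i\pi_{k(i)}\bar\lambda_i+O(\varepsilon\Gamma)$.

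For the $W^+$ terms, let $i\in A_0$. At time $z$ into a 0-long main job, $\lambda_i\ge\rho_i(z-L_i)$. Thus
$$\sum_{A_0}(c_i-\pi_0)\bar\lambda_i\ge\sum\nolimits^*_{\text{0-long main}}\Big(\frac{W^+x^2}2-x\sum_iw_iL_i\Big).$$
For each job, the subtracted term is at most $C\pi_0x^2/\Lambda^6$.

Combining these bounds with (8) gives $\mathrm{val}_6\le(1+O(\varepsilon))\mathrm{OPT}$.

### 6.5 Bounding the backlogs pointwise

Use $\lambda(t)\le V(t)$ and $\lambda(t_0^-)\ge V(t_0)-u$ in (10). This gives
$$Z_k^6(t)\le V_k(t)+C\Lambda^2v_k. \tag{12}$$

For each tight key $k$, raise an alarm on every component of $\{V_k>\Lambda^4v_k/2\}$ on which $V_k$ somewhere exceeds $\Lambda^4v_k$. Such a component has length at least $\Lambda^4\sigma_k/2$. Markov's inequality and $b_k\ge\Gamma$ give $\phi\le C/\Lambda^4$. By Lemma 5, $\mathrm{val}_5\le(1+O(\varepsilon))\mathrm{OPT}$, and (12) still holds for $Z_k^5$.

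Let $k$ be a key. While $V_k>\Lambda^4v_k$, exception (E1) ensures that only jobs of $A_k$ are released with rank at most $k$. Lemma 5(a) and (12) therefore give $Z_k^5\le2\Lambda^4v_k$.

If $k$ lies in the group of key $j$, the definition of keys gives $Z_k^4\le Z_j^5+2u_k\le3\Lambda^4v_k$.

### 6.6 Rounding

Round the production of extra jobs and of case-2 main jobs down to $\mathcal G_i$. Extra jobs keep overhead $s_i$. Main jobs keep their lengths; since $\rho_iT_i\le Cs_i$ in case 2, their overhead grows by at most $Cs_i/M$.

At most $C\rho_iL_i/M$ production is removed per frame. Release it at the frame end as closing jobs. The new overhead per frame is at most $s_i+Cs_iL_i/(MT_i)$.

One unit of spare speed absorbs the rate of this overhead. What remains is a backlog of at most $Cu_k/M$ at level $k$, plus that of one setup per frame, which is bounded by (9).

Next move every ordinary job back to the start of its slot, treating frame-end jobs as lying in the last slot. Move every pinned job back to a multiple of $h$. The allowance $\rho_iL_i/M$ preserves the bound on ideal production, even if pinned jobs also move to their slot starts. Marks remain disjoint, because each was followed by a gap of at least $\eta v_0/\Lambda\ge h$.

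At time $t$, $Z_k$ grows by at most the length moved across $t$. This is $O(\Lambda^4v_k)$, and its weighted mean is at most $C\Lambda^2\Gamma/M$. The value of $R$ at a job's release grows by at most $L_i/M$.

Closing jobs have $\sum^*(K_i+\|J\|)\le C\Gamma/\Lambda^2$. The remaining changes to the value are at most $C\Lambda^2\Gamma/M$. This proves Proposition 8. ∎

## 7. The dynamic program

**Proposition 9.** For each $\Lambda$, a polynomial-time algorithm either fails or returns a compactly described periodic plan with $Z_k^2\le\Lambda^6v_k$, together with an upper bound on its $\mathrm{val}_2$. For the $\Lambda$ of Proposition 8 it succeeds, and the bound is at most $(1+O(\varepsilon))\mathrm{OPT}$.

*Proof.* In this proof, "bounded" means bounded in terms of $M$ and the earlier constants.

Fix a bounded $D$ with $v_{k-D}\le v_k/\Lambda^4$ for all $k\ge D$. Let $\tau_k$ be the power of two in $(\sigma_k/2,\sigma_k]$. Put $\hat\tau_k=\Lambda^{14}\tau_k$. Put $\check\tau_k=\tau_{k-D}$, or $\check\tau_k=h$ if $k<D$.

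Call $\mathrm{In}_k-(1-2\eta g_k)\tau$ the *net input* of an interval of length $\tau$. In every plan,
$$\text{the net input of an interval of length at most }\check\tau_k\text{ is at least }-v_k/\Lambda. \tag{13}$$
Indeed, $A_{k-D}$ alone releases at least $r_{k-D}\tau-2u_{k-D}$. For $k<D$, use $h\le v_0/\Lambda$.

Let $P$ be the largest of all $L_i$ and $M\hat\tau_k$. A *cell* is a dyadic subinterval of $[0,P)$ of length at least $h$. It has $M$ equal *parts*. The number $S$ of cell lengths is polynomial.

Let $\iota$ be a power of two of order $M^{-2}(n+S)^{-3}$. Let $\mathcal N$ consist of the nonnegative integers, up to the largest possible job count, that have at most $1+\log_2(1/\iota)$ significant binary digits. This set has polynomial size. Rounding down to it loses a fraction at most $\iota$.

**Patterns.** A *pattern* for a frame specifies a count in $\mathcal N$ for each slot and allowed type. This determines the closing jobs. The pattern must be a valid frame when all jobs are released at slot starts. There are polynomially many patterns, and validity needs checking only at boundedly many breakpoints.

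The cost of a pattern consists of its setup costs, its penalties, the terms $-\pi_{\rm rank}x^2/2$, and its ideal holding cost
$$c_i\Big(\sum_J\ell_J(t_J-t_F+\ell_J/2)-\rho_iL_i^2/2+\rho_iL_i^2/M\Big).$$
Pinned jobs are charged as if released at the ends of their slots. The total overcharge is negligible.

**Few levels and lengths matter at each scale.** In a cell of length $\tau$, commodity $i$ is *slow* if $L_i>\tau$ and *fast* otherwise. Level $k$ is *active* if $\check\tau_k\le\tau\le M\hat\tau_k$. Since $\sigma_k$ grows geometrically, boundedly many levels are active.

A length $x$ is *live* if it is eligible for a slow commodity and $\check\tau_{p(x)}\le\tau$. Boundedly many lengths are live. To see this, let $j$ be the last level with $\sigma_j\le\tau$, or $-1$ if there is none.

- A witness $k$ satisfies $k\le p(x)+D\le j+3D+1$. So boundedly many witnesses exceed $j$.
- A witness $k\le j$ is a key with $g_j\le g_k\le\Lambda^4g_j$. There are boundedly many such keys.

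Each witness accounts for boundedly many standard lengths.

**States.** The state of a cell records its length $\tau$ and the following data.

1. For each part and live length, a *quota* in $\mathcal N$. It bounds the number of pinned jobs of that length from slow commodities released in the part.
2. For each part and active $k$, an upper bound on the length of ordinary jobs released at its left endpoint by slow commodities of $A_k$ with $L_i\le M\hat\tau_k$. This is a multiple of $\iota v_k$ and at most $\Lambda^3v_k$.
3. For each part, an upper bound on $\sum(c_i-\pi_0)\ell$ over ordinary jobs of slow commodities of $A_0$ released there. This is a multiple of $\iota\Gamma$ and at most $\Lambda^3\Gamma$.
4. An upper bound on the overhead of the fast commodities in the cell. This is a multiple of $\iota\kappa\tau$ and at most $C\kappa\tau$.
5. For each $k$ with $\check\tau_k\le\tau\le\hat\tau_k$, values $y_k(t)\in[0,4\Lambda^5v_k]$ at the endpoints and at the multiples of $\tau_k$ in the cell. These are multiples of $\iota v_k$.

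There are polynomially many states.

**Transitions.** Choose a pattern for each commodity with $L_i=\tau$. Add its contributions to items 1–3, rounding up in items 2 and 3. Subtract its overhead, rounded up, from item 4. To keep the intermediate counts in $\mathcal N$, process these commodities in a fixed order; after each one, choose new quotas in $\mathcal N$ that are at least the old quotas plus its counts.

Then halve the cell and its parts.

- For a length that stays live, the two new quotas must sum to at least the old one. If the part has length at most $h$, the right quota is zero.
- Items 2 and 3 go to the left half of their part.
- The two new overhead bounds must sum to at most what remains.
- The children inherit the values $y_k$ and choose the new ones. Inside a cell of length $\hat\tau_k$, they must agree at their common endpoint.

**Tests and charges.**

- A cell $[a,b)$ of length $\hat\tau_k$ must have $y_k(a)=3\Lambda^5v_k$ and $y_k(b)\le2\Lambda^5v_k$.
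- In a cell $[a,b)$ with $\check\tau_k\le\tau\le\tau_k$, all fast commodities lie in $A_k$. Let $\widehat{\mathrm{In}}$ be the sum of $\tau\sum_{\rm fast}\rho_i$, item 4, the entries of item 2 for $k$, and the total length allowed by quotas with $p(x)\le k$. Require
$$y_k(b)\ge y_k(a)+\widehat{\mathrm{In}}-(1-2\eta g_k)\tau-v_k/(\Lambda^{16}S). \tag{14}$$
- In a cell of length $\check\tau_k$, charge $\Delta_ky_k(b)\check\tau_k$.
- In a cell of length $L_*$, after adding patterns, the rank-0 quotas must describe disjoint marks inside the cell, each starting at the left endpoint of its part. Charge item 3 times the resulting $R$.

Dynamic programming minimizes the sum of pattern costs and charges in polynomial time. Its choices form a polynomial-size directed acyclic graph.

**Soundness.** Pass the pinned jobs down from each part to its halves, filling the left quota first. When a length stops being live, or the recursion ends, release its jobs at the left endpoints of their parts. This gives a plan.

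The quantity $\widehat{\mathrm{In}}$ bounds the true input, except for ordinary jobs with $L_i>M\hat\tau_k$. Those jobs are released only at multiples of $\hat\tau_k$, with total length at most $u_k$ each time.

Fix a cell $[a,b)$ of length $\hat\tau_k$. Any subinterval $[t_0,t)$ with endpoints on the $\check\tau_k$-grid is a union of at most $\Lambda^{14}+2S$ tested cells. Its net input is therefore at most
$$y_k(t)-y_k(t_0)+v_k/\Lambda+u_k\mathbf 1[t_0=a].$$
In particular, the whole cell has negative net input. By (13) and periodicity, the backlog entering any such cell is at most $2\Lambda^5v_k+2v_k/\Lambda$. This is less than $y_k(a)-u_k$.

Using (13) again gives $Z_k^2(t)\le y_k(t^+)+3v_k/\Lambda$, where $t^+$ is the next grid point. Thus $Z_k^2\le\Lambda^6v_k$, and $\mathrm{val}_2$ is at most the program's cost divided by $P$, plus $C\Gamma/\Lambda$.

**Completeness.** Take the plan of Proposition 8 on $[0,P)$. We first thin it so that all required counts lie in $\mathcal N$.

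Work from small cells to large ones, reversing the order of the transitions. Whenever a pattern count or a quota is needed, delete jobs until the surviving count lies in $\mathcal N$, and record that count. For a quota, delete from the commodity with the largest share. The recorded counts satisfy all quota inequalities and never exceed the original counts.

For each commodity, slot and type, we delete a fraction $O((n+S)^2\iota)$. Move the deleted production to the closing jobs. This does not increase a frame's overhead, and it adds at most the deleted length to the last slot. The change in cost is negligible.

Use the resulting totals, rounded up, for items 2–4. In a tested cell, $\widehat{\mathrm{In}}$ exceeds the input of the plan before thinning by $O(v_k/(MS))$.

On a cell $[a,b)$ of length $\hat\tau_k$, take $y_k$ to be the rounded value of
$$Z_k^3(t^-)+\big(3\Lambda^5v_k-Z_k^3(a^-)-\eta g_k(t-a)\big)^+,$$
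computed before thinning. The endpoint conditions hold. So does (14), because the second summand falls at rate at most $\eta g_k$.

The second summand has mean at most $v_k/\Lambda$. By (13), sampling the first summand on the grid overestimates its mean by at most $v_k/\Lambda$. So the expected cost per unit time is at most $\mathrm{val}_3+O(\varepsilon\Gamma)$, and some outcome attains this bound. ∎

Propositions 7 and 9 give a schedule and a computed upper bound $U$ on its cost, with $U\le(1+O(\varepsilon))\mathrm{OPT}$. Taking $L=U/(1+O(\varepsilon))$ proves Theorem 1 for balanced instances.

## 8. A dominant commodity

Put $\omega_i=1-\rho_i+(W-w_i)/c_i$. If every $\omega_i\ge\vartheta$, the instance is balanced with parameter $\vartheta/4$, and we run the algorithm above with that accuracy.

Otherwise, say $\omega_1<\vartheta$. We first rescale to $\omega_1=\vartheta$, then adapt the algorithm, and finally undo the rescaling.

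### 8.1 Rescaling

Let $\mu=\vartheta/\omega_1$. Define a primed instance by
$$1-\rho_1'=\mu(1-\rho_1),\qquad\rho_i'=\mu\rho_i\ \ (i\ne1),\qquad K_i'=K_i/\mu,$$
with the same $c_i$ and $s_i$. It has $\omega_1'=\vartheta$.

Given a cyclic schedule, multiply the production intervals of commodity 1 by $\rho_1'/(\mu\rho_1)$ and keep all other durations. The function $Y=q_1/\rho_1$ is unchanged at corresponding times. These times and the other workloads satisfy
$$t'=t/\mu+(1-1/\mu)Y,\qquad q_i'=q_i+(\mu-1)\rho_iY. \tag{15}$$

Setup costs per unit time are unchanged. By (1), $\bar Y$ is the average of $Y$ over the times when commodity 1 is not produced, so it is unchanged too.

A unit of fluid of $i\ne1$ with delay $z$ gets delay $z/\mu+(1-1/\mu)Y$, with $Y$ evaluated at its production time. So the holding cost of $i$ increases by $(\mu-1)w_i$ times the mean of these values of $Y$.

The function $Y$ falls at rate at most $\gamma=2(1-\rho_1)$. By Lemma 2, that mean is at most $\gamma\bar q_i/\rho_i+3\bar Y$. Hence $\mathrm{OPT}'\le(1+O(\vartheta))\mathrm{OPT}$.

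The inverse map increases cost by a factor of at most $1+O(\vartheta)$. It may make some $q_i$ negative, which we repair in Section 8.3.

### 8.2 The case $\omega_1=\vartheta$

Drop the primes. Put $W'=W-w_1\le\vartheta c_1$, $v=\Gamma/c_1$ and $y^*=v/\xi^4$. We list the changes to Sections 3–7. The constant $C$ may now depend on $\vartheta$. Sizes $\|J\|$ are used only for $i\ne1$.

**Scales.** Take $\pi_0=c_1$, $k(1)=0$ and $k^+(i)=k(i)$.

Lemma 3 holds without the term $\alpha_1E_1$, with a constant independent of $\vartheta$. Indeed, (1) for $A=\{1\}$ bounds $\pi_0(E_0+\sum_{i\ne1}E_i)$, the other loads are at most $1/2$, and $E_1$ does not occur in $E(z)$ for $z<\pi_0$.

The first two inequalities in that proof also give $\vartheta c_1E_1=O(\Gamma)$. Hence $f_1=\Omega(\vartheta/v)$.

Let $T_1$ be a power of two in $[v/\vartheta,2v/\vartheta)$. Then $\hat K_1/T_1=O_\varepsilon(\Gamma)$, so $s_1/T_1=O_\varepsilon(\kappa)$. Since $\kappa\le\vartheta$, we get $s_1=O_\varepsilon(v)$.

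Set $a_1=\Gamma$, $\sigma_{-1}=T_1$ and $L_1=L_*=T_1/\xi^3$. Allow $2L_1/(\xi v)$ jobs per frame of commodity 1, and put $U_1=\rho_1+4s_1/(\xi v)$. Lemma 4 and (4) remain valid.

**Plans.** Level-0 commodities are now never pinned and have no penalties. Delete the $W^+$ term from $\psi$. Pinned jobs no longer carry marks.

Instead, each job of commodity 1 marks $[t_J,t_J+x_J)$, cut off at the next release of commodity 1 and at the frame end. Among simultaneous jobs, only a longest one has a nonempty mark. Frames of commodity 1 must satisfy:

- **(G1)** The frame's production released strictly before any time $t$ in it is at least $\rho_1(t-t_F-2y^*)$.
- **(G2)** Each job's mark has length at least $x-s_1-2y^*$.

A bulk frame of commodity 1 is a single job, released at the last slot start not after $t_F+(1-\rho_1)L_1$. It satisfies both conditions, because $(1-\rho_1)L_1\le2v/\xi^3\le y^*/2$.

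In Lemma 5, replacing a frame of commodity 1 may now increase $R$, by at most $L_1$. A component of $\bigcup I^*$ has length $\tau\ge\Lambda^3\sigma_0$. On it this costs at most $L_1\sum_{i\ne1}w_i(\tau+2L_i)\le C\Gamma\tau$. So the lemma still holds.

**Proposition 7.** Only the level-0 step changes. Commodity 1 has $c_1-\pi_0=0$. For the others, use (7) with all jobs $B$ included in $F$.

By (3), (5) and (G2), we have $\pi_0\bar F=O_\xi(\mathrm{val}_2+\Gamma)$. In particular, the unmarked portions of commodity 1's jobs contribute at most $(s_1+2y^*)U_1$ to $\bar F$. Since $W'\le\vartheta\pi_0$, Lemma 6 gives the required bound.

**Proposition 8.** Drop exception (E2). The jobs of $i\ne1$ are as before. Construct each frame of commodity 1 as follows.

Let $t^*$ be the first time at which the frame's arrived but unproduced fluid in the reference reaches $y^*$. If this does not happen within the frame, let $t^*$ be the frame end.

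Before $t^*$, consider each portion of a reference lot that produces this frame's fluid. If it has size at least $\xi v$, release it as a job at its start. Otherwise put it in a buffer, which is released as in case 1 when it reaches $\zeta v$.

At $t^*$, release all the frame's remaining production as one *final job*, with the buffer content last. All these jobs have overhead $s_1$.

The bound on ideal production holds because $y^*\ge(1-\rho_1)L_1$. Conditions (G1) and (G2) hold with room to spare. They survive Section 6.6, where these jobs are rounded like extra jobs.

Let $\lambda_1(t)$ be the non-buffer fluid that final jobs have ideally produced and the reference has not. Then $\lambda_1\ge0$, $0\le q_1-\lambda_1\le U_1L_1$, and (8) holds.

Inequality (10) holds with $\nu_1=0$ and buffer error $O(\zeta v)$. Commodity 1 contributes two terms to res, both without the factor $1+\zeta$. One is the remaining ideal production of the final job. The other is the rest of the current portion and its setup, if that portion releases a job. Their mean exceeds $\frac12\sum^*x^2$ by $O_\varepsilon(\zeta s_1)$, which has negligible cost.

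At most three setups per frame are not matched to reference setups: one for a portion cut off by the frame end, one for the final job, and one for the closing job. Their setup cost is $O_\varepsilon(\xi^3\Gamma)$. By (9), their backlog costs $O_\eta(\xi^3\Gamma)$.

It remains to bound the $R$ term. Let $F(t)$ be the time to the frame end if $t\ge t^*$, and 0 otherwise. Jobs of $i\ne1$ are released at frame ends or within their own reference blocks. At those times, $R\le F+O(y^*)$. Rounding adds $O(y^*)+L_i/M$. The quantity $W'y^*\le\vartheta\Gamma/\xi^4$ is negligible.

If $t^*$ precedes the frame end, then $q_1\ge y^*/2$ at the frame end. This has probability $O(\xi^4)$ by Markov's inequality. So $\bar F=O(\xi T_1)$. Since $W'T_1\le2\Gamma$, Lemma 6 shows that the $R$ term is negligible.

**Proposition 9.** Restrict the patterns of commodity 1 by (G1) and (G2). In a cell of length $L_*$, compute $R$ from the chosen pattern and omit the test on rank-0 quotas.

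We thus obtain a schedule for the rescaled instance of cost at most $(1+O(\varepsilon))$ times its optimum.

### 8.3 Undoing the rescaling

Continue with the unprimed notation of Section 8.2. Fix $i\ne1$ and a time $t$. Let $t_1$ be the latest release time among the jobs of $i$ that have started by $t$. Put $\ell_{\max}=\rho_iT_i/\xi^3$. Nonnegativity of $q_i^0$ at time $t_1+\ell_{\max}$ gives
$$q_i(t)\ge\rho_i(t-t_1-\ell_{\max}).$$

Commodity 1 has rank 0, and ties are broken by release time. So all its jobs released before $t_1$ are complete. By (G1), $Y(t)\le t-t_1+3y^*$.

By (15), the workload of $i$ in the original instance is therefore at least
$$q_i-\rho_iY\ge-\rho_i(\ell_{\max}+3y^*).$$
Adding the constant stock $\rho_i(\ell_{\max}+3y^*)$ restores feasibility. Since $\rho_i\le\vartheta$, its total cost is at most
$$\vartheta\xi^{-3}\sum_ia_i+3\vartheta\xi^{-4}\Gamma,$$
which is negligible. We again obtain a schedule and a computed upper bound on its cost that is at most $(1+O(\varepsilon))\mathrm{OPT}$. This proves Theorem 1. ∎

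For fixed $\varepsilon$, all scales used above and their reciprocals are bounded by a polynomial in $n$, $1/\kappa$ and the largest integer in the input. So they have polynomial encoding length. Expanding the graph and running the dispatching rule lists a full period within the time stated after Theorem 1.

## References

1. F. Afrati et al. Approximation schemes for minimizing average weighted completion time with release dates. *FOCS*, 1999.
2. S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. *Journal of the ACM* 45, 1998.
3. E. E. Bomberger. A dynamic programming approach to a lot size scheduling problem. *Management Science* 12, 1966.
4. O. J. Boxma and W. P. Groenendijk. Pseudo-conservation laws in cyclic-service systems. *Journal of Applied Probability* 24, 1987.
5. A. Cobham. Priority assignment in waiting line problems. *Operations Research* 2, 1954.
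6. G. Gallego and D. X. Shaw. Complexity of the ELSP with general cyclic schedules. *IIE Transactions* 29, 1997.
7. W.-L. Hsu. On the general feasibility test of scheduling lot sizes for several products on one machine. *Management Science* 29, 1983.
8. C. Kenyon, N. Schabanel and N. Young. Polynomial-time approximation scheme for data broadcast. *STOC*, 2000. arXiv:cs/0205012.
9. J. Rogers. A computational approach to the economic lot scheduling problem. *Management Science* 4, 1958.
10. D. Segev. A constant-factor approximation for economic lot scheduling. arXiv preprint, November 2026.
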